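\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\title{Aspherical Manifolds with Center \\ from the Borromean Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Cappell, Weinberger and Yan that a closed aspherical manifold can have a fundamental group with center $\Z$ and still admit no circle action. The obstruction is an intersection number mod $3$, and there are examples in every dimension $\ge 5$.
\end{abstract}

\section{Introduction}

A manifold is aspherical when its universal cover is contractible. Its fundamental group then carries all of its homotopy theory, and one may ask whether the group also predicts its symmetries. By work of Borel \cite{borel} and of Conner and Raymond \cite{cr1}, an orbit of an effective circle action on a closed aspherical manifold represents a nontrivial central element. Conner and Raymond asked whether, conversely, a nontrivial center always produces a circle action. The answer is yes in dimension $3$ \cite{cj,gabai}. Cappell, Weinberger and Yan \cite{cwy} found counterexamples, with center $\Z$, in dimension $6$ and in dimensions $\ge 8$.

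Their proof, the only earlier one known to us, builds on the counterexamples of Block and Weinberger \cite{bw} to Nielsen realization. It starts from exotic involutions on tori, which come from the nonvanishing of Cappell's UNil groups. It then uses relative hyperbolization, the rigidity of tori, surgery on homology manifolds, surgery obstructions for pseudoequivalences, and the Novikov conjecture with coefficients.

The proof given here uses none of these. Apart from standard algebraic topology, it rests on two classical results: Smith's theorem on fixed sets of periodic maps, and the reflection group trick of Davis. Both are stated where they are needed. The proof also covers dimensions $5$ and $7$, in which examples were expected in \cite{cwy}.

\begin{theorem*}
In every dimension $\ge 5$, there is a closed orientable aspherical manifold whose fundamental group has center $\Z$, and on which every continuous circle action is trivial.
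\end{theorem*}

The generator $z$ of the center will have two different cube roots $x$ and $y$. A circle action would turn them into two maps of period $3$ on the universal cover, with disjoint fixed sets. By Smith theory, the quotient of each fixed set by the centralizer of the root carries the mod $3$ homology of that centralizer. So it is enough to find cycles that come from the two centralizers and have intersection number $\pm1$ in a suitable cover. They are obtained by reflection from two linked rotation axes in a $3$-manifold.

Several ideas are borrowed. The plan of using a symmetry that exists on only part of a manifold, and of obtaining the center from a power of the stable letter of a mapping torus, is from \cite{bw,cwy}. Smith theory on the universal cover is the method of Borel, Conner and Raymond \cite{borel,cr1,cr2}. The equivariant reflection trick was used to obstruct group actions by Davis and Leary \cite{dl}. Trees of link exteriors like the one in Step 1 appear in Freedman's work on four-dimensional surgery \cite{freedman}, and with finite symmetries in that of Freedman and Skora \cite{fs}. Four-manifolds with free fundamental group and hyperbolic intersection form are also reflected, for another purpose, in \cite{pd4}. Step 2 carries out by hand a twisted case of the familiar fact that a four-dimensional surgery problem with zero obstruction becomes solvable after crossing with a circle \cite{wall}.

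We note that there are positive results on Nielsen realization for cyclic groups of odd order when the expected fixed set has small dimension \cite{dlueck,kremer}. The expected fixed sets here have codimension $2$.

\section{Construction}

Steps 1 to 3 build the manifold, Step 4 finds the two cycles, and Step 5 excludes circle actions. The manifolds in the first two steps are smooth, with corners rounded, and afterwards we regard them as PL manifolds.

\bigskip

\noindent{\bf Step 1}. A $4$-manifold with linked axes in its boundary.

\bigskip

Let $\rho$ be the rotation of $D^4\subset\mathbb C^2$ that multiplies the first coordinate by $e^{2\pi i/3}$, and let $C\subset S^3$ be its fixed circle. Closing the braid $(\sigma_1\sigma_2^{-1})^3$ around the axis $C$ gives the Borromean rings $L_0,L_1,L_2$ in their usual symmetric position. Each $L_j$ is unknotted and, with indices mod $3$,
\begin{equation}\label{link}
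\rho(L_j)=L_{j+1},\qquad \lk(L_i,L_j)=0\quad(i\ne j),\qquad \lk(L_j,C)=1.
\end{equation}

Take two $4$-balls $A,B$ with this link in their boundaries, and three $4$-balls $V_0,V_1,V_2$ with the Hopf link in their boundaries. Glue a tubular neighborhood of the first Hopf component in $\pa V_j$ to one of $L_j$ in $\pa A$, and a tubular neighborhood of the second to one of $L_j$ in $\pa B$, matching the zero framings. We choose the gluings for $j=0$ and transport them by $\rho$. The result is a compact $4$-manifold $X$ with a diffeomorphism $h$ of order $3$, which is $\rho$ on $A$ and on $B$ and takes $V_j$ to $V_{j+1}$. Since $\rho$ preserves orientation, $X$ is orientable and $h$ preserves orientation.

A disk in $A$ bounded by $L_j$ and a coordinate disk in $V_j$ together form an embedded $2$-sphere $e_j$. Using $B$ and the other coordinate disk, we get an embedded $2$-sphere $f_j$. We take $e_j=h^je_0$ and $f_j=h^jf_0$. Because the framings match, these spheres have trivial normal bundles. The spheres $e_j$ and $f_j$ meet only at the center of $V_j$, where they are transverse.

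The five balls are glued in the pattern of a graph with two vertices $A,B$ and three edges $V_j$. Unfolding the graph to a trivalent tree gives a cover $\wt X$. It is a tree of $4$-balls glued along solid tori, so it is simply connected. Let $\Gamma$ be the group of all lifts to $\wt X$ of powers of $h$. Fix lifts $\wt A,\wt B$ at adjacent vertices, and let $a,b$ be the lifts of $h$ that rotate them. The group $\Gamma$ preserves the two types of vertices and is simply transitive on the edges, so
\[
\Gamma=\langle a\rangle*\langle b\rangle\cong\Z_3*\Z_3.
\]
Put $Y=\pa\wt X$. The fixed sets of $a$ and $b$ in $Y$ are the axes $C_a\subset\pa\wt A$ and $C_b\subset\pa\wt B$.

\begin{lemma}\label{four}
\emph{(i)} The reduced homology of $\wt X$ is concentrated in degree $2$, where the lifts of the $e_j$ and $f_j$ form a basis. Two basis spheres have intersection number zero unless they are the pair that cross in a lift of some $V_j$.

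\emph{(ii)} The circle $C_b$ bounds a finite $2$-chain $\Sigma$ in $Y$ with $\Sigma\cdot C_a=\pm1$.
\end{lemma}

\begin{proof}
(i) By Mayer--Vietoris, the reduced homology is free on one class of degree $2$ for each solid torus of the gluing, represented by the sphere through its core. Spheres that pass through different Hopf balls can meet only in a common lift of $A$ or $B$. Their intersection number there is $\pm\lk(L_i,L_j)=0$.

(ii) The manifold $Y$ is a tree of Borromean exteriors joined by Hopf exteriors $T^2\times I$. In the exterior in $\pa\wt B$, the axis $C_b$ is homologous to the sum of the three meridians, by \eqref{link}. In a Hopf exterior, a meridian of one component is parallel to a longitude of the other. So $C_b$ is homologous to a sum of three longitudes, up to signs, one in each of the three neighboring Borromean exteriors. By \eqref{link}, each longitude bounds a $2$-chain in its own exterior, and this chain has intersection number $\pm1$ with the axis of that exterior. Let $\Sigma$ be the sum of all the chains used. Exactly one of the three neighbors contains $C_a$, so $\Sigma\cdot C_a=\pm1$.
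\end{proof}

\bigskip

\noindent{\bf Step 2}. Making the mapping torus aspherical.

\bigskip

The mapping torus $T(h)$ is the quotient of $\wt X\times\R$ by the group
\[
\pi=\{(g,n)\in\Gamma\times\Z\colon g\text{ covers }h^n\},\qquad (g,n)(q,t)=(gq,t+n).
\]
Put $x=(a,1)$, $y=(b,1)$ and $z=(1,3)$. Then
\[
x\ne y,\qquad x^3=y^3=z.
\]
Since $z$ is central and $\pi/\langle z\rangle=\Gamma$ has trivial center, the center of $\pi$ is $\langle z\rangle$.

A regular neighborhood $R$ of $e_0\cup f_0$ in $X$ is $S^2\times S^2$ minus the interior of a ball $D^4$, with $e_0=S^2\times\mathrm{pt}$ and $f_0=\mathrm{pt}\times S^2$. Let $I=[\frac13,\frac23]$, and form the boundary connected sum
\[
R'=(D^3\times S^2)\cup(D^4\times I)\cup(S^2\times D^3).
\]
Here the bottom of $D^4\times I$ is attached to the first summand and the top to the last, each along that same ball in $S^2\times S^2$. Thus $\pa R'=\pa(R\times I)$. In $R'$, the bottom copy of $e_0$ and the top copy of $f_0$ bound disks.

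Let $P$ be the compact orientable $5$-manifold obtained from $T(h)$ by replacing $R\times I$ with $R'$. Both pieces and their common boundary are simply connected. Hence $\pi_1P=\pi$, and the universal cover $\wt P$ is obtained from $\wt X\times\R$ by making the replacement in every lift of $R\times I$. In particular $\pa\wt P=Y\times\R$, with the same action of $\pi$.

\begin{lemma}\label{fill}
$\wt P$ is contractible.
\end{lemma}

\begin{proof}
Cut $\wt P$ along the levels $\wt X\times n$, $n\in\Z$, and let $Z_n$ be the piece between levels $n$ and $n+1$. The replacements in $Z_n$ occur at the lifts of $h^nR$. These lifts exhibit $\wt X$ as the connected sum of a manifold $X_n$ with a locally finite family of copies of $S^2\times S^2$. The reduced homology of $X_n$ is the orthogonal complement of these summands in $H_2(\wt X)$. By Lemma \ref{four}(i), it has as a basis the classes of the lifts of $e_j,f_j$ with $j\not\equiv n$ mod $3$.

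The piece $Z_n$ is $X_n\times[n,n+1]$ with, for each summand, a copy of $D^3\times S^2$ attached at the bottom and a copy of $S^2\times D^3$ attached at the top, along $4$-balls. So its reduced homology is concentrated in degree $2$, and has one basis element $c'_n$ for each basis sphere $c$ of $\wt X$. If $c$ lifts $e_n$, then its top copy represents $c'_n$ and its bottom copy is zero. If $c$ lifts $f_n$, then its bottom copy represents $c'_n$ and its top copy is zero. For all other $c$, both copies represent $c'_n$.

Write $c_n$ for the class of $c$ at level $n$, and consider the Mayer--Vietoris map
\[
\bigoplus_nH_2(\wt X\times n)\longrightarrow\bigoplus_nH_2(Z_n).
\]
It sends the triple $c_{n+1},c_{n+2},c_{n+3}$ to
\[
\begin{array}{llll}
c'_n-c'_{n+1},\quad & c'_{n+1}-c'_{n+2},\quad & c'_{n+2} & \text{if $c$ lifts $e_n$},\\[3pt]
-c'_{n+1}, & c'_{n+1}-c'_{n+2}, & c'_{n+2}-c'_{n+3}\quad & \text{if $c$ lifts $f_n$}.
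\end{array}
\]
The map is the direct sum of these $3\times3$ blocks, which are triangular with diagonal entries $\pm1$. So it is an isomorphism, and the simply connected manifold $\wt P$ is acyclic.
\end{proof}

\bigskip

\noindent{\bf Step 3}. Closing up by reflections.

\bigskip

Fix $k\ge0$. Let $N=P\times T^k$ and $\Pi=\pi_1N=\pi\times\Z^k$. The center of $\Pi$ is $\Pi_0=\langle z\rangle\times\Z^k$. The universal cover $\wt N$ is contractible, and its boundary is $(Y\times\R^k)\times\R$.

Take a PL triangulation of $\pa X\times T^k$ invariant under $h\times\mathrm{id}$, subdivide it barycentrically, and lift it to a triangulation $K$ of $Y\times\R^k$, with vertex set $S$. The group $\Pi$ acts on $K$ with kernel $\langle z\rangle$. There are finitely many orbits of vertices, and each is infinite. Because of the subdivision, $K$ is a flag complex, adjacent vertices lie in different orbits, and the fixed set of each element is a subcomplex.

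For $s\in S$, let $D_s$ be the closed dual cell of $s$, and call $D_s\times\R\subset\pa\wt N$ the \emph{mirror} of $s$. Define
\begin{align*}
W&=\langle\, s\in S\mid s^2=1,\ ss'=s's\text{ if $s,s'$ are adjacent}\,\rangle,\\
U&=(W\times\wt N)\,/\,\big((w,q)\sim(ws,q)\text{ if $q$ is in the mirror of }s\big).
\end{align*}

\begin{theorem*}[Davis {\cite[\S\S10, 15]{davis1}, \cite[\S11.1]{davis2}}]
Let $W$ be the right-angled Coxeter group of a flag complex. Suppose a contractible polyhedron has a locally finite family of subpolyhedra (mirrors) indexed by the vertices, such that an intersection of mirrors is contractible if the indices span a simplex and is empty otherwise. Then the space obtained by gluing copies of the polyhedron as above is contractible.
\end{theorem*}

Dual cells have this intersection property, so $U$ is contractible. The mirrors cover $\pa\wt N$ and locally meet like the faces of an orthant, so $U$ is a manifold without boundary. The group $W\rtimes\Pi$ acts properly and cocompactly on $U$ by
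\[
wg\cdot[w',q]=[w\,g(w'),gq].
\]
Each point stabilizer is conjugate to a subgroup of $W$ generated by the vertices of a (possibly empty) simplex.

Let $E$ be the elementary abelian $2$-group with one generator for each $\Pi$-orbit in $S$. Let $W_0$ be the kernel of the natural map $W\to E$, and put
\[
G=W_0\rtimes\Pi=\ker(W\rtimes\Pi\to E),\qquad M=U/G.
\]
The point stabilizers inject into $E$, so $G$ acts freely. Thus $M$ is a closed aspherical manifold of dimension $5+k$ with fundamental group $G$. It is orientable, because $\Pi$ preserves orientation and each element of $W_0$ is a product of an even number of reflections.

\begin{lemma}\label{center}
The center of $G$ is $\langle z\rangle\cong\Z$.
\end{lemma}

\begin{proof}
The element $z$ is central in $\Pi$ and acts trivially on $S$, so it is central in $G$. Conversely, let $wg$ be central, with $w\in W_0$ and $g\in\Pi$. Then $g\in\Pi_0$, so $w$ commutes with $\Pi$. The set of generators in a reduced word for an element of $W$ depends only on the element \cite[\S4.1]{davis2}. For $w$, this set is finite and $\Pi$-invariant. It is therefore empty, and $w=1$.

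Now $g$ commutes with $W_0$. If $s\ne s'$ lie in the same orbit, then $ss'\in W_0$, so $g$ preserves the set $\{s,s'\}$. Using two different choices of $s'$ gives $gs=s$. So $g$ acts trivially on $K$, and $g\in\langle z\rangle$.
\end{proof}

\bigskip

\noindent{\bf Step 4}. Two cycles with intersection number $\pm1$.

\bigskip

Let $W_a,W_b\subset W$ be generated by the vertices of the subcomplexes $C_a\times\R^k$ and $C_b\times\R^k$, and let $E_a,E_b$ be their images in $E$. No $\Pi$-orbit meets both subcomplexes, so $E_a\cap E_b=1$. Both subcomplexes are invariant under $\Pi_0$. So we may define subgroups of $G$ by
\[
G'=W_0\rtimes\Pi_0,\qquad G_a=(W_0\cap W_a)\rtimes\Pi_0,\qquad G_b=(W_0\cap W_b)\rtimes\Pi_0.
\]
Since $x$ fixes the generators of $W_a$, it commutes with $G_a$. Likewise $y$ commutes with $G_b$.

\begin{lemma}\label{cycles}
There are finite cycles $\hat\alpha$ in $U/G_a$ and $\hat\beta$ in $U/G_b$, of dimensions $3+k$ and $2$, whose images in $U/G'$ have intersection number $\pm1$.
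\end{lemma}

\begin{proof}
The manifold $N'=\wt N/\Pi_0$ is a chamber in each of these three quotients. Its boundary is $Y\times T^{k+1}$, and by Lemma \ref{fill} it is homotopy equivalent to $T^{k+1}$. So the $(k+2)$-cycle $C_a\times T^{k+1}$ bounds a chain $\alpha$ in $N'$. We take $\alpha$ to be a product in a collar of $\pa N'$. Let $\beta$ be the chain $\Sigma\times\mathrm{pt}$ of Lemma \ref{four}(ii), pushed into the collar away from its boundary $C_b\times\mathrm{pt}$. Then $\alpha$ and $\beta$ meet only in the interior of $N'$, and
\[
\alpha\cdot\beta=\pm\,\Sigma\cdot C_a=\pm1.
\]

The group $E_a=(W_a\rtimes\Pi_0)/G_a$ acts on $U/G_a$, and similarly $E_b$ acts on $U/G_b$. Let $\sgn\colon E\to\{\pm1\}$ send each generator to $-1$, and put
\[
\hat\alpha=\sum_{\epsilon\in E_a}\sgn(\epsilon)\,\epsilon\alpha,\qquad
\hat\beta=\sum_{\epsilon\in E_b}\sgn(\epsilon)\,\epsilon\beta.
\]
A subcomplex of $K$ is covered by the dual cells of its own vertices. So after subdivision, each simplex of $\pa\alpha$ is fixed pointwise by a generator $s$ of $E_a$. Its contributions to $\pa\hat\alpha$ from $\epsilon$ and $\epsilon s$ cancel. Thus $\hat\alpha$ is a cycle, and for the same reason so is $\hat\beta$.

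The manifold $U/G'$ is the union of the chambers $\epsilon N'$, $\epsilon\in E$, whose interiors are disjoint. The folding map $U/G'\to N'$, induced by $[w,q]\mapsto q$, sends a common point of the two cycles to a common point of $\alpha$ and $\beta$. So such a point lies in the interior of a chamber $\epsilon N'$, and $\epsilon\in E_a\cap E_b=1$. The intersection number is therefore $\alpha\cdot\beta$.
\end{proof}

\bigskip

\noindent{\bf Step 5}. Every circle action on $M$ is trivial.

\bigskip

\begin{theorem*}[Smith; see {\cite[Chapter III, \S7]{bredon}}]
Let $p$ be a prime, and let $f$ be a homeomorphism of a contractible manifold with $f^p=\mathrm{id}$. Then the fixed set of $f$ has the mod $p$ \v Cech cohomology of a point.
\end{theorem*}

The following consequence goes back to Borel, Conner and Raymond. We include the proof.

\begin{lemma}\label{smith}
\emph{(i)} Let $f$ be a homeomorphism of $U$ with $f^p=\mathrm{id}$, $p$ prime, and with fixed set $F$. Suppose $f$ commutes with a subgroup $J\subset G$. Then for every open neighborhood $O$ of $F/J$ in $U/J$, the map $H_*(O;\Z_p)\to H_*(U/J;\Z_p)$ is onto.

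\emph{(ii)} A homeomorphism of $U$ that has finite order and commutes with $G$ is the identity.
\end{lemma}

\begin{proof}
(i) The group $J$ acts freely and properly on $F$ and on $U$, and both spaces are mod $p$ acyclic. Compare the Cartan--Leray spectral sequences of the two coverings in sheaf cohomology \cite[Chapitre V]{groth}, which here agrees with \v Cech cohomology. They show that the restriction
\[
H^*(U/J;\Z_p)\to\check H^*(F/J;\Z_p)
\]
is an isomorphism, both sides being $H^*(J;\Z_p)$. It factors through $H^*(O;\Z_p)$, so restriction to $O$ is injective. Over a field, this is equivalent to the assertion.

(ii) We may assume $f^p=\mathrm{id}$ for a prime $p$. Apply (i) with $J=G$. The mod $p$ fundamental class of $M$ does not come from the complement of any point, so $F/G=M$.
\end{proof}

\begin{proof}[Proof of the main theorem]
The manifold $M$ is closed, orientable and aspherical, its dimension $5+k$ is any number $\ge5$, and its fundamental group has center $\Z$. Suppose that $\R/\Z$ acts nontrivially on $M$. The action lifts to a flow $\phi_t$ on $U$ that commutes with $G$. Then $\phi_1$ is a central deck transformation, so $\phi_1=z^m$ for some $m$ by Lemma \ref{center}.

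If $m=0$, then Lemma \ref{smith}(ii) gives $\phi_t=\mathrm{id}$ for all rational $t$, and the action is trivial by continuity. So $m\ne0$. The map $z^{-1}\phi_{1/m}$ has finite order and commutes with $G$, so $\phi_{1/m}=z$ by the same lemma. Hence $\psi=\phi_{1/(3m)}$ commutes with $G$ and satisfies $\psi^3=z$.

For $g\in G$, let
\[
F_g=\{u\in U\colon \psi u=gu\}.
\]
These closed sets are pairwise disjoint because $G$ acts freely, and they form a locally finite family because $G$ acts properly. Moreover $\gamma F_g=F_{\gamma g\gamma^{-1}}$ for $\gamma\in G$. No element of $G'$ conjugates $x$ to $y$, since $x\ne y$ in $\Pi$ and the projection $G\to\Pi$ takes $G'$ into the center. It follows that the images of $F_x$ and $F_y$ in $U/G'$ are disjoint closed sets. Choose disjoint open neighborhoods $O_x,O_y$ of them.

Now $F_x$ is the fixed set of $\psi^{-1}x$. This map commutes with $G_a$, and its cube is $z^{-1}x^3=\mathrm{id}$. Apply Lemma \ref{smith}(i) to the preimage of $O_x$ in $U/G_a$. It shows that the image of $\hat\alpha$ in $U/G'$ is homologous mod $3$ to a cycle in $O_x$. In the same way, the image of $\hat\beta$ is homologous mod $3$ to a cycle in $O_y$. So their intersection number is $0$ mod $3$, which contradicts Lemma \ref{cycles}.
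\end{proof}

\end{document}
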